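\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}\newtheorem{Exa}[Thm]{Example}
\def\C{\mathbb C}\def\N{\mathbb N}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\L{\mathcal L}\def\M{\mathcal M}\def\O{\mathcal O}\def\K{\mathcal K}
\def\eps{\varepsilon}
\def\Aut{\operatorname{Aut}}\def\Fin{\operatorname{Fin}}
\def\Im{\operatorname{Im}}

\begin{document}
\title{On the complexity of classifying complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prescribe the biholomorphisms between certain Stein surfaces by marking them with rigid jets, and deduce that biholomorphic equivalence is not a Borel relation in any dimension $n\ge2$. We also show that it lies strictly below the universal orbit equivalence relation and, for $n\ge4$, strictly above graph isomorphism.
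\end{abstract}
\maketitle

\section{Introduction}

Given $n\ge1$, the connected complex manifolds of dimension $n$ are coded by the points of a standard Borel space $\M_n$, on which biholomorphism is an analytic equivalence relation $\cong_n$. Such relations are compared by \emph{Borel reducibility}: $E\le_BF$ if there is a Borel map $\theta$ with $xEy\Leftrightarrow\theta(x)F\theta(y)$, and $E<_BF$ if moreover $F\not\le_BE$. Answering a question of {\sc Becker-Henson-Rubel}~\cite{BHR}, {\sc Hjorth-Kechris}~\cite{HK} proved that $\cong_1$ is Borel and bireducible with the universal countable Borel equivalence relation. For $n\ge2$ they showed that $\cong_n$ is not reducible to the isomorphism relation $\cong_{\rm gr}$ of countable graphs. (See \cite{BS} for recent work on other classes of manifolds.)

This leaves the position of $\cong_n$ open for $n\ge2$. To our knowledge, it has not been decided whether $\cong_n$ is Borel, whether it lies above $\cong_{\rm gr}$, or whether it is as complicated as the universal orbit equivalence relation $E_{\rm orb}$ of Polish group actions. The last is the complexity of isometry of Polish metric spaces \cite{GK}, of isomorphism of separable $C^*$-algebras \cite{Sa} and of homeomorphism of compact metric spaces \cite{Zi}. We answer the first and third questions in all dimensions, and the second for $n\ge4$.

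\begin{Thm}\label{main}
Let $n\ge2$.
\begin{enumerate}
\item[(i)] The relation $\cong_n$ is complete analytic, hence not Borel. This holds already for Stein manifolds.
\item[(ii)] We have $\cong_n\ <_B E_{\rm orb}$. In fact $E_2\not\le_B\ \cong_n$.
\item[(iii)] If $n\ge4$, then $\cong_{\rm gr}\ <_B\ \cong_n$.
\end{enumerate}
\end{Thm}

Here $E_2$ is the relation on $\F_2^\N$ given by $\sum_{x_j\ne y_j}(j+1)^{-1}<\infty$, which is induced by a Polish group action. Thus for $n\ge4$ the classification of complex manifolds is strictly intermediate between the two standard benchmarks. We do not identify $\cong_n$ with a previously studied relation, and we do not know whether (iii) holds for $n=2,3$.

The proof of (i) shares the general idea of marking with a construction of {\sc Kim-Zaitsev}~\cite{KZ}. They decorate a symmetric CR-manifold with a sequence of marks that can be told apart by their jets, the $k$-th mark being distributed over an orbit of the $k$-th approximation to a given group. An automorphism has to respect the marks, and this confines it to the given group, which need not be a Lie group. A complex manifold has no local invariants, so our marks are jets of holomorphic sections of growing order, each recorded by a curve added to $\Delta^*\times\C$. Here $\Delta$ is the unit disc and $\Delta^*=\Delta\setminus\{0\}$.

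To state what the marks achieve, fix a partition of $\N=\{0,1,\dots\}$ into infinite sets $J_1,J_2,\dots$, and algebraically independent real numbers $\eps_j$ with
\begin{equation}\label{eps}
(1+1/\nu)^j\le\eps_j\le2(1+1/\nu)^j,\qquad j\in J_\nu .
\end{equation}
Let $H$ be the additive group of all $b\in\O(\Delta)$ of the form $b=\sum c_j\eps_jz^j$ with $c_j\in\Z$. Write $\bar b\in\F_2^\N$ for the sequence $(c_j \bmod 2)$, and $\bar b|_k$ for its first $k$ terms. A \emph{pattern} is a sequence $A=(A_k)_{k\ge0}$ of subsets $A_k\subset\F_2^k$ with $A_0=\F_2^0$.

\begin{Thm}\label{group}
There are a Stein surface $X$, containing $\Delta^*\times\C$ as a dense open set, and Stein open sets $X_A\supset\Delta^*\times\C$ in $X$, depending in a Borel way on the pattern $A$, with the following properties.
\begin{enumerate}
\item[(i)] $X_A=X$ if $A_k=\F_2^k$ for all $k$.
\item[(ii)] If no $A_k$ is empty, the biholomorphisms $X_A\to X_{A'}$ are exactly the extensions of the maps $(z,w)\mapsto(z,w+b(z))$ with $b\in H$ and $A'_k=A_k+\bar b|_k$ for all $k$.
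\end{enumerate}
\end{Thm}

The following example shows which translations are available.

\begin{Exa}\label{columns}
Call $h\in\F_2^\N$ \emph{column-finite} if its support meets every $J_\nu$ in a finite set. These are precisely the sequences $\bar b$ with $b\in H$. Indeed, by \eqref{eps}, convergence of $b$ in $\Delta$ forces $c_j=0$ for all but finitely many $j$ in each $J_\nu$. Conversely, if $h$ is column-finite and $c_j\in\{0,1\}$ represents $h_j$, then $\limsup(c_j\eps_j)^{1/j}\le1+1/\nu$ for every $\nu$. In particular, the patterns $A_k=\{x|_k\}$ and $A'_k=\{y|_k\}$ give biholomorphic surfaces if and only if $x-y$ is column-finite.
\end{Exa}

Theorem~\ref{group} also yields a global holomorphic counterpart of the examples in \cite{KZ}.

\begin{Cor}
There is a Stein surface whose automorphism group is totally disconnected but not discrete, and so is not a Lie group of finite or infinite dimension.
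\end{Cor}

Indeed, $\Aut(X)=H$, and the integers $c_j$ are continuous functions that separate its points. Choose $j_\nu\in J_\nu$. Then $\eps_{j_\nu}z^{j_\nu}\to0$ locally uniformly as $\nu\to\infty$, and the corresponding automorphisms tend to the identity in each of the charts \eqref{chart} below.

Several ideas are borrowed. Fibrewise translations by holomorphic functions enter this subject in \cite{HK}. Our surfaces are transcendental versions of those of {\sc Danielewski}~\cite{Da} and {\sc Fieseler}~\cite{Fi}, whose description by trees is developed in \cite{Du}. The coding of trees by cosets follows {\sc Solecki}~\cite{So}. The proof of Theorem~\ref{main}(ii) combines Montel's theorem with the orbit continuity argument of {\sc Hjorth}~\cite{Hj} and a block construction as in \cite{DH}, and it uses the Hilbert cube as in \cite{RZ}. General facts of descriptive set theory are taken from \cite{Ke}.

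\section{Spaces of manifolds and systems of jets}

We first fix the coding. Let $B_r\subset\C^n$ be the open ball of radius $r$ about $0$. A \emph{coded manifold} is a connected complex $n$-manifold $Y$ together with holomorphic embeddings $\iota_i\colon B_3\to Y$, $i\in\N$, such that $Y=\bigcup_i\iota_i(B_1)$. It is determined by its \emph{code}, the family of closed sets
$$R_{ij}=\{(z,w)\in B_3\times B_3:\iota_i(z)=\iota_j(w)\}.$$
We give the closed subsets of $B_3\times B_3$ the compact metrizable topology of Kuratowski convergence. By Montel's theorem, being the graph of a biholomorphism between open sets is a Borel condition. The cocycle, covering and connectedness conditions are Borel as well, so the codes form a standard Borel space $\M_n$. Restricting charts to rational balls converts the atlases of \cite{HK} into such codes in a Borel way, and the converse passage is immediate. A biholomorphism $Y\to Y'$ is recorded by the code of the union of the two atlases. Hence $\cong_n$ is analytic.

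In a fixed manifold $W$, choose a countable family of embeddings of $B_3$ such that every open $U\subset W$ is covered by the images of $B_1$ under the members with range in $U$. Listing these members codes a connected nonempty $U$, in a way that is Borel in the closed set $W\setminus U$. All the manifolds we construct are coded in this way.

By a \emph{jet} $s$ of \emph{length} $|s|=k\ge0$ we mean a polynomial of degree less than $k$, considered together with $k$. A jet $s$ \emph{extends} $t$ if $|s|\ge|t|$ and $s\equiv t\bmod z^{|t|}$.

\begin{Def}
A \emph{system} is a nonempty countable set $\L$ of jets none of which extends another. The surface $X(\L)$ is obtained by gluing copies $U_s=\Delta\times\C$, $s\in\L$, with coordinates $(z,u)$, to $\Delta^*\times\C$ by
\begin{equation}\label{chart}
w=s(z)+z^{|s|}u,\qquad z\ne0 .
\end{equation}
We write $L_s$ for the line $\{z=0\}$ in $U_s$.
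\end{Def}

Two distinct jets $s,t\in\L$ differ in some degree below both lengths. Hence the sets $\{|z|<r,\ |u|<R\}$ in $U_s$ and in $U_t$ are disjoint for given $R$ and small $r$. So $X(\L)$ is Hausdorff, and is a connected complex surface. The function $z$ is holomorphic on it, and its zero set is the locally finite disjoint union of the lines $L_s$.

If every jet of $\L'$ extends a jet of $\L$, the identity of $\Delta^*\times\C$ extends to a holomorphic map $X(\L')\to X(\L)$. This \emph{natural map} is the identity on $U_s$ for $s\in\L\cap\L'$. If $s$ properly extends $t\in\L$, it collapses $L_s$ to the point of $L_t$ whose coordinate $u$ is the coefficient of $z^{|t|}$ in $s$.

\begin{Exa}
The jet of length $0$ gives $\Delta\times\C$. The two jets $\pm1$ of length $1$ give the part of the Danielewski surface $zx=w^2-1$ that lies over $\Delta$.
\end{Exa}

We now introduce the marks. For real numbers $\tau_0,\tau_1,\dots$ and $m\in(\frac12\Z)^k$, consider the jet of length $k$
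$$s_m=\sum_{j<k}\big(m_j\eps_j+\sqrt{-1}\,\tau_j\big)z^j .$$
Call it \emph{active} if all $m_j$ are integers. Call it a \emph{mark} if $k\ge1$, the entries $m_0,\dots,m_{k-2}$ are integers, and $m_{k-1}$ is not. The marks form a system $\L_\infty$.

\begin{Prop}\label{stein}
The numbers $\tau_k\ge k^k$ can be chosen so that $X:=X(\L_\infty)$ is Stein.
\end{Prop}

We need two lemmas. The first serves for the proof of the proposition, and the second describes all biholomorphisms between surfaces of this kind.

\begin{Lem}\label{modif}
Suppose that $X(\L)$ is Stein. Let $\L_0\subset\L$, and let $D\subset\C$ be nonempty, closed and discrete. Form $\L'$ by replacing each $t\in\L_0$ with the jets $t+cz^{|t|}$, $c\in D$, of length $|t|+1$. Then $X(\L')$ is Stein.
\end{Lem}

\begin{proof}
Take an entire function $g_0$ whose zeros are the points of $D$, all simple. By Cartan's extension theorem there is $g\in\O(X(\L))$ that equals $g_0(u)$ on $L_t$ for $t\in\L_0$ and vanishes on the other lines. Let $\rho\colon X(\L')\to X(\L)$ be the natural map. Then $g\circ\rho$ vanishes on $\{z=0\}$, so $x=(g\circ\rho)/z$ is holomorphic.

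We claim that $(\rho,x)\colon X(\L')\to X(\L)\times\C$ is a closed embedding. Over $U_t$ with $t\notin\L_0$ its image is a graph. Over $U_t$ with $t\in\L_0$, consider the smooth hypersurface $\{zx=g(z,u)\}$, whose part over $z=0$ is $\{0\}\times D\times\C$. In the new chart $u=c+zu'$ we have
$$x|_{z=0}=\partial_zg(0,c)+g_0'(c)u',\qquad g_0'(c)\neq0 .$$
So $(\rho,x)$ maps $\rho^{-1}(U_t)$ biholomorphically onto this hypersurface. The claim follows, and with it the lemma.
\end{proof}

\begin{Lem}\label{iso}
Let $\L,\L'$ be systems with more than one element and with the same minimal length. The biholomorphisms $X(\L)\to X(\L')$ are exactly the extensions of the maps
$$(z,w)\mapsto(\lambda z,\,a(z)w+b(z)),\qquad|\lambda|=1,\quad a,b\in\O(\Delta),$$
where $a$ has no zeros and
\begin{equation}\label{action}
s\mapsto(as+b)(z/\lambda)\ \bmod z^{|s|}
\end{equation}
is a length-preserving bijection of $\L$ onto $\L'$.
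\end{Lem}

\begin{proof}
Let $\Phi$ be a biholomorphism. By Liouville's theorem $z\circ\Phi$ is independent of $u$ in every chart, and the same is true for $\Phi^{-1}$. So $\Phi$ covers an automorphism of $\Delta$. It fixes $0$, the only point with a disconnected fibre, and is therefore a rotation $z\mapsto\lambda z$.

On $\Delta^*\times\C$ the map $\Phi$ thus has the stated form, with $a,b\in\O(\Delta^*)$. It maps each $U_s$ onto some $U_{s'}$, and $s\mapsto s'$ is a bijection. In these charts it reads
\begin{equation}\label{inchart}
u'=\frac{a(z)z^{|s|}u+a(z)s(z)+b(z)-s'(\lambda z)}{(\lambda z)^{|s'|}} .
\end{equation}
Both coefficients of this affine function of $u$ are holomorphic on $\Delta$, and the leading one has no zeros. Hence $a$ is meromorphic at $0$, of order $|s'|-|s|$ for every $s$. The minimal lengths agree, so this order is $0$. The constant term now shows that $b$ is holomorphic at $0$ and that $s'$ is given by \eqref{action}. The converse also follows from \eqref{inchart}.
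\end{proof}

\begin{proof}[Proof of Proposition~\ref{stein}]
Let $Z_k$ be the surface of the system consisting of the marks of length at most $k$ and the active jets of length $k$. It depends only on $\tau_0,\dots,\tau_{k-1}$. We have $Z_0=\Delta\times\C$, and $Z_{k+1}$ arises from $Z_k$ as in Lemma~\ref{modif}, with $\L_0$ the set of active jets and $D=\frac12\eps_k\Z+\sqrt{-1}\,\tau_k$. So every $Z_k$ is Stein.

Let $\Omega_k\subset Z_k$ be the complement of the lines of the active jets. It is also an open subset of $Z_{k+1}$ and of $X$, and the $\Omega_k$ increase to $X$. The natural maps $X\to Z_k$ therefore provide holomorphic functions that separate points and give local coordinates. It remains to arrange that $X$ is holomorphically convex.

Suppose that $\tau_0,\dots,\tau_{k-1}$ have been chosen. Fix a compact exhaustion $(K_{k,l})_l$ of $\Omega_k$ and put $K_k=\bigcup_{j\le k}K_{j,k}$. The holomorphic hull $\widehat K_k$ of $K_k$ in $Z_k$ is compact, so it meets finitely many lines, each in a bounded set. Choose $\tau_k\ge k^k$ so large that $\widehat K_k$ contains no point of an active line with $\Im u=\tau_k$.

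The natural map $Z_{k+1}\to Z_k$ sends $Z_{k+1}\setminus\Omega_k$ to such points. It also sends the hull $C_k$ of $K_k$ in $Z_{k+1}$ into $\widehat K_k$. Hence $C_k$ is a compact subset of $\Omega_k$. The natural map $X\to Z_{k+1}$ is the identity on $\Omega_k$ and sends $X\setminus\Omega_k$ outside $\Omega_k$. Therefore the hull of $K_k$ in $X$ lies in $C_k$. Every compact subset of $X$ lies in some $K_k$, so $X$ is holomorphically convex.
\end{proof}

\section{Realization of certain equivalence relations by complex manifolds}

We begin by showing that the marks are rigid, and then pass to the lower bounds in Theorem~\ref{main}.

\begin{proof}[Proof of Theorem~\ref{group}]
Let $X$ be given by Proposition~\ref{stein}. For a pattern $A$, let $\L_A$ consist of the marks $s_m$ of length $k+1$, $k\ge0$, such that
$$(m_0,\dots,m_{k-1})\bmod2\ \in A_k .$$
Put $X_A=X(\L_A)\subset X$. Its complement is a union of lines, which depends on $A$ in a Borel way. This complement is empty or a closed hypersurface, so $X_A$ is Stein by \cite{DG}. Assertion (i) is clear.

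Every $\L_A$ contains all marks of length $1$, so Lemma~\ref{iso} applies. The translations listed in (ii) carry $\L_A$ onto $\L_{A'}$ and hence are biholomorphisms. Conversely, let $(\lambda,a,b)$ define a biholomorphism $X_A\to X_{A'}$, and write $a=\sum a_jz^j$ and $b=\sum b_jz^j$. By hypothesis $\L_A$ contains marks of every positive length.

Take $s\in\L_A$ of length $k+1$. The members of $\L_A$ of that length which agree with $s$ below degree $k$ form the set $s+\Z\eps_kz^k$, and the same description holds in $\L_{A'}$. The map \eqref{action} carries one such set onto another and multiplies differences by $a_0\lambda^{-k}$. Thus $a_0\lambda^{-k}=\pm1$ for all $k$, and $a_0,\lambda\in\{\pm1\}$.

Suppose that $a_d\ne0$ for some $d\ge1$. Given $j\ge0$, take $s\in\L_A$ of length $j+d+1$. Then $s+2\eps_jz^j\in\L_A$ as well. The coefficients of $z^{j+d}$ in the images of these two marks differ by $\pm2a_d\eps_j$. Both images are marks, so
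$$2a_d\,\eps_j/\eps_{j+d}\in\Z\setminus\{0\}.$$
Taking $j=0$ and $j=d+1$, we find that $\eps_0\eps_{2d+1}/(\eps_d\eps_{d+1})$ is rational. This contradicts algebraic independence. Hence $a\equiv a_0$.

The coefficient of $z^k$ in any mark of length $k+1$ has imaginary part $\tau_k$. Therefore
$$\Im b_k=(\lambda^k-a_0)\tau_k .$$
Since $\tau_k\ge k^k$ and $b$ converges, $\lambda^k=a_0$ for all large $k$. So $\lambda=a_0=1$ and all $b_k$ are real. The real part of the same coefficient lies in $(\frac12+\Z)\eps_k$, which gives $b_k\in\Z\eps_k$. Thus $b\in H$. Finally, the equality $\L_A+b=\L_{A'}$ says that $A'_k=A_k+\bar b|_k$ for all $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(i)}]
The trees $T\subset\N^{<\N}$ with an infinite branch form a complete analytic set \cite[27.1]{Ke}. Identify $\N$ with $\N^{<\N}\times\N$ so that $0$ corresponds to $(\emptyset,0)$ and the sets $J_\nu$ correspond to the columns $\{t\}\times\N$. For a tree $T$, consider the linear equations over $\F_2$
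\begin{equation}\label{system}
h_{t,m}+h_{t,m+1}=h_{t^\frown m,0}\quad\text{for all }t,m,\qquad h_{t,0}=0\quad\text{for }t\notin T .
\end{equation}

We claim that $T$ has an infinite branch if and only if \eqref{system} has a column-finite solution with $h_{\emptyset,0}=1$. Given a branch $x$, put $h_{t,m}=1$ exactly when $t$ is an initial segment of $x$ and $m\le x(|t|)$. This is such a solution. Conversely, let $h$ be such a solution and suppose that $h_{t,0}=1$. Then $t\in T$. As the column of $t$ has finite support, there is $m$ with $h_{t,m}=1$ and $h_{t,m+1}=0$, so that $h_{t^\frown m,0}=1$. Starting from $t=\emptyset$, this produces a branch.

For $c\in\F_2$ and $k\ge1$, let $A^c_k(T)$ be the set of $v\in\F_2^k$ with $v_0=c$ that satisfy all the equations \eqref{system} involving only unknowns of index less than $k$. This defines patterns $A^0(T)$ and $A^1(T)$, which are Borel functions of $T$. The set $A^0_k(T)$ is a linear subspace, and $A^1_k(T)$ is either empty or one of its cosets. Hence $A^1_k(T)=A^0_k(T)+v$ if and only if $v\in A_k^1(T)$. By Theorem~\ref{group}, Example~\ref{columns} and the claim,
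$$X_{A^0(T)}\cong X_{A^1(T)}\iff T\text{ has an infinite branch}.$$
This proves (i) for $n=2$.

For $n>2$ we use the Stein manifolds $X_A\times\Delta^{n-2}$. As in Lemma~\ref{iso}, a biholomorphism between two of them covers an automorphism of $\Delta\times\Delta^{n-2}$ that preserves $\{0\}\times\Delta^{n-2}$. Such an automorphism of the polydisc is the product of a rotation of $\Delta$ and an automorphism of $\Delta^{n-2}$. Restricting to a slice, we obtain a biholomorphism between the surfaces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(iii)}]
By \cite{HK} we have $\cong_n\ \not\le_B\ \cong_{\rm gr}$, so only the reduction has to be constructed. Let $Y$ be the blow-up of $\C^2$ at the points $p_i=(i,0)$, $i\in\N$, with exceptional curves $E_i$. For $G\subset\N\times\N$ put
$$W_G=\Big((Y\times Y)\setminus\bigcup_{(i,j)\in G}E_i\times E_j\Big)\times\mathbb P^{n-4}.$$

Every permutation $\sigma$ of the points $p_i$ extends to an automorphism of $\C^2$ \cite{RR}. Indeed, one composes the shears $(x,y+x)$, $(x+f(y),y)$ and $(x,y-g(x))$, where $f,g$ are entire with $f(i)=\sigma(i)-i$ and $g(\sigma(i))=i$. This automorphism lifts to $Y$. So $W_G\cong W_{G'}$ whenever $G'=(\sigma\times\sigma')(G)$ for permutations $\sigma,\sigma'$.

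Conversely, let $\Phi\colon W_G\to W_{G'}$ be biholomorphic, and let $\beta,\beta'$ be the projections to $\C^4$. Let $\Pi$ be the union of the planes $\{p_i\}\times\C^2$ and $\C^2\times\{p_j\}$. Over $\C^4\setminus\Pi$ the map $\beta'\circ\Phi$ descends to a holomorphic map, which extends to $F\colon\C^4\to\C^4$ because $\Pi$ has codimension $2$. The same argument for $\Phi^{-1}$ shows that $F$ is an automorphism.

The fibre of $\beta$ is empty exactly over the points $(p_i,p_j)$ with $(i,j)\in G$. It has dimension greater than $n-4$ exactly over the other points of $\Pi$. So $F$ preserves $\Pi$ and permutes its planes. Two distinct planes meet if and only if they belong to different families, so $F$ preserves or exchanges the two families. It follows that $G'$ or its transpose equals $(\sigma\times\sigma')(G)$ for some $\sigma,\sigma'$.

Now let $\Gamma$ be a graph on $\N$. Index the second copy of $\N$ by the two-element subsets of $\N$ together with one more symbol $*$. Let $G(\Gamma)$ consist of all pairs $(i,*)$ and all pairs $(i,e)$ where $e$ is an edge of $\Gamma$ containing $i$. One element of the second copy is related to the whole first copy, but no element of the first is related to the whole second. This excludes transposition. Moreover, the edges of $\Gamma$ are exactly the two-element sections of $G(\Gamma)$ over the second copy. Hence $\Gamma\mapsto W_{G(\Gamma)}$ is a Borel reduction.
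\end{proof}

\section{Upper bounds for biholomorphic equivalence}

The two halves of Theorem~\ref{main}(ii) both come from Montel's theorem. We start with the easier one. For a compact metrizable space $S$, let $\K(S)$ be the space of its compact subsets with the Hausdorff topology.

\begin{Prop}\label{upper}
The relation $\cong_n$ is Borel reducible to the orbit equivalence relation of a continuous action of the homeomorphism group of the Hilbert cube $Q=[-1,1]^\N$.
\end{Prop}

\begin{proof}
Let $Y$ be a coded manifold and $Y^+=Y\cup\{\infty\}$ its one-point compactification, with $\infty$ isolated if $Y$ is compact. In each chart consider $\chi=\max(0,1-|z|/2)$ and the real and imaginary parts of the components of $\chi z/2$, all extended by zero. These functions embed $Y^+$ into the face $\{x_0=1\}$ of $Q$, in a way that is Borel in the code.

For an open set $U\subset Y$ and a holomorphic function $f\colon U\to\overline\Delta$ put
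$$\Gamma(U,f)=\operatorname{graph}(f)\cup\big((Y^+\setminus U)\times\overline\Delta\big)\in\K(Q\times\overline\Delta).$$
The family $\mathcal F(Y)$ of all these sets is compact. Indeed, given $(U_m,f_m)$, pass to a subsequence such that $Y^+\setminus U_m$ converges to a set $Y^+\setminus U$. Each compact subset of $U$ lies in almost all $U_m$. So a further subsequence of $(f_m)$ converges locally uniformly on $U$ to some $f$, and then $\Gamma(U_m,f_m)\to\Gamma(U,f)$.

A compact set $\Gamma\subset Y^+\times\overline\Delta$ belongs to $\mathcal F(Y)$ if and only if it contains $\{\infty\}\times\overline\Delta$ and the following holds for each closed rational ball in a chart: either $\Gamma$ has a full fibre over some point of the ball, or it is a holomorphic graph over the interior. This is a Borel condition on the pair $(Y,\Gamma)$. Its sections are compact, so $Y\mapsto\mathcal F(Y)\in\K(\K(Q\times\overline\Delta))$ is Borel \cite[28.8]{Ke}.

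Every homeomorphism between closed subsets of a face of $Q$ extends to $Q$ \cite{An}. So a biholomorphism $Y\to Y'$ yields a homeomorphism of $Q$ carrying $\mathcal F(Y)$ to $\mathcal F(Y')$. Conversely, such a homeomorphism maps $Y^+$ onto $Y'^+$. It respects $\infty$, the only point over which every $\Gamma(U,f)$ has a full fibre. It also carries bounded holomorphic functions on open sets to holomorphic functions, and so restricts to a biholomorphism.
\end{proof}

For the other half we measure biholomorphisms in the given charts. For a biholomorphism $\Phi\colon Y\to Y'$ of coded manifolds, $k\in\N$ and $0<r<3$, let
$$\|\Phi\|_{k,r}=\max_{i\le k}\ \sup_{z\in B_r}\big|(\iota'_i)^{-1}\Phi\,\iota_i(z)-z\big| ,$$
with the value $\infty$ if one of these maps is not defined on all of $B_r$. If $\|\Phi\|_{k,r}\le\eta<\min(r,3-r)$, then
\begin{equation}\label{rules}
\|\Psi\Phi\|_{k,r}\le\eta+\|\Psi\|_{k,r+\eta},\qquad\|\Phi^{-1}\|_{k,r-\eta}\le\eta .
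\end{equation}
The first inequality is immediate. The second follows from Brouwer's fixed point theorem.

For $g\in\F_2^\N$ put $\|g\|=\sum_{g_j\ne0}(j+1)^{-1}$. The set $I=\{g:\|g\|<\infty\}$ is a Polish group under this norm, and its cosets are the classes of $E_2$. Let $\Fin\subset I$ be the countable subgroup of finitely supported sequences.

From now on, $\theta\colon\F_2^\N\to\M_n$ is a Borel map such that $\theta(x)\cong\theta(x+g)$ for all $x$ and all $g\in I$. Let $d_{k,r}(x,y)$ be the infimum of $\|\Phi\|_{k,r}$ over all biholomorphisms $\Phi\colon\theta(x)\to\theta(y)$. The sets $\{d_{k,r}<\eta\}$ used below are analytic, and so have the Baire property.

\begin{Lem}\label{jump}
There is a $\Fin$-invariant dense $G_\delta$ set $C\subset\F_2^\N$, on which $\theta$ is continuous, with the following property. For all $y\in C$, $k,N\in\N$ and $\eta>0$ there is $g\in\Fin$, supported in $[N,\infty)$, such that
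$$\|g\|\ge1\qquad\text{and}\qquad d_{k,2.2}(y,y+g)<\eta .$$
\end{Lem}

\begin{proof}
Fix $k$. For $\delta>0$ let $S_\delta$ be the set of all $y$ such that $d_{k,2.8}(y,y+g)<0.1$ for comeagre many $g$ in the ball $\{\|g\|<\delta\}$ of $I$. This set is analytic by \cite[29.22]{Ke}.

We first show that $S=\bigcup_{m\ge1}S_{1/m}$ is comeagre. Fix $x$. To a biholomorphism $\Phi\colon\theta(x)\to\theta(x+g)$ attach the tuple $e(\Phi)=(\Phi^{-1}\iota_i)_{i\le k}$ of embeddings $B_3\to\theta(x)$, where the $\iota_i$ are the charts of $\theta(x+g)$. The space of such tuples is second countable in the compact-open topology. It can therefore be covered by countably many sets $\mathcal N_l$ such that, for $e,e'\in\mathcal N_l$, every $(e'_i)^{-1}e_i$ is defined on $B_{2.8}$ and is within $0.05$ of the identity. Let $I_l$ be the set of $g\in I$ admitting a $\Phi$ with $e(\Phi)\in\mathcal N_l$. Then $I=\bigcup_lI_l$, and by considering $\Phi'\Phi^{-1}$ we get
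$$d_{k,2.8}(x+g,x+g')<0.1\qquad\text{for }g,g'\in I_l .$$
Outside a meagre set, each $g\in I_l$ has a neighbourhood $V$ such that $I_l$ is nonmeagre in every nonempty open subset of $V$. For such $g$ the analytic set $\{g':d_{k,2.8}(x+g,x+g')<0.1\}$, which contains $I_l$, is comeagre in $V$. Thus $x+g\in S$ for comeagre many $g\in I$. Since $x$ was arbitrary, the Kuratowski--Ulam theorem shows that $S$ is comeagre.

Next let $y,y'\in S_\delta$ with $\|y-y'\|<\delta$. The balls of radius $\delta$ about $y$ and $y'$ in their common coset overlap. So there are a point $v$ and biholomorphisms $\Phi\colon\theta(y)\to\theta(v)$, $\Phi'\colon\theta(y')\to\theta(v)$ whose $(k,2.8)$-norms are less than $0.1$. By \eqref{rules}, the map $F=(\Phi')^{-1}\Phi$ satisfies
\begin{equation}\label{bounded}
F\colon\theta(y)\to\theta(y'),\qquad\|F\|_{k,2.6}\le0.2 .
\end{equation}

Call $(O,\delta)$ \emph{good} if $O$ is a basic open subset of $\F_2^\N$, $\delta>0$ is rational, and $S_\delta$ is comeagre in $O$. The sets $O$ of the good pairs have dense union, because $S$ is comeagre. Fix a good pair, $N\in\N$ and $\eta>0$. Let $P$ be the analytic set of all $y$ for which some $g\in\Fin$, supported in $[N,\infty)$, satisfies
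$$\|g\|\ge\delta/4,\qquad d_{k,2.3}(y,y+g)<\eta .$$
We claim that $P$ is comeagre in $O$.

Otherwise $P\cap O'$ is meagre for some nonempty open $O'\subset O$. Choose $y\in O'$ whose $\Fin$-orbit misses the meagre sets $P\cap O'$ and $O\setminus S_\delta$. Choose $g_m\in\Fin$ with disjoint supports in $[N,\infty)$, such that $\delta/4\le\|g_m\|<\delta$ and $y+g_m\in O'$. This is possible because the weights $(j+1)^{-1}$ tend to zero and have infinite sum. Then $y$ and all $y+g_m$ lie in $S_\delta$, and \eqref{bounded} gives maps $F_m\colon\theta(y)\to\theta(y+g_m)$.

Let $f_{m,i}\colon B_{2.6}\to B_3$, $i\le k$, be their expressions in the charts. By Montel's theorem there are $m\ne m'$ such that $|f_{m',i}-f_{m,i}|<\eta/2$ on $B_{2.5}$ for all $i\le k$. By \eqref{rules}, the inverse of $f_{m,i}$ maps $B_{2.3}$ into $B_{2.5}$. Hence $\|F_{m'}F_m^{-1}\|_{k,2.3}<\eta$. So $g=g_m+g_{m'}$ shows that $y+g_m\in P\cap O'$. This contradiction proves the claim.

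The Borel map $\theta$ is continuous on a comeagre set. We can therefore choose a $\Fin$-invariant dense $G_\delta$ set $C$ on which $\theta$ is continuous and which has two more properties. First, for every $k$ it is covered by the sets $O$ of the good pairs. Second, $C\cap O\subset P$ for all $k$, all good pairs, all $N$ and all rational $\eta>0$.

Let $y\in C$, $k$, $N$ and a rational $\eta<0.1$ be given. Take a good pair with $y\in O$, and increase $N$ so that changes in $[N,\infty)$ preserve $O$. Fix an integer $M\ge4/\delta$. Starting from $y$, use the inclusion $C\cap O\subset P$ successively $M$ times, with $\eta/M$ in place of $\eta$ and with each support beyond the preceding ones. The sum $g$ of these steps has $\|g\|\ge1$, and \eqref{rules} gives $d_{k,2.2}(y,y+g)<\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(ii)}]
Proposition~\ref{upper} gives $\cong_n\ \le_BE_{\rm orb}$. Since $E_2\le_BE_{\rm orb}$, it remains to show that no $\theta$ as above is a reduction of $E_2$.

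Let $C=\bigcap_mO_m$ be given by Lemma~\ref{jump}, with $O_m$ open. Take $x_0\in C$, put $Y=\theta(x_0)$, and fix a compact exhaustion $(K_m)$ of $Y$. We construct points $x_m\in C$ and biholomorphisms $\Psi_m\colon Y\to\theta(x_m)$, starting with the identity $\Psi_0$. Write $\iota_i^m$ for the charts of $\theta(x_m)$ and $\kappa^m_i=\Psi_m^{-1}\iota_i^m\colon B_3\to Y$.

At step $m$, choose $k_m$, larger than its predecessors, such that the sets $\kappa_i^m(B_1)$ with $i\le k_m$ cover $K_m$. Choose $N_m$, larger than its predecessors and beyond all supports used so far, such that every sequence agreeing with $x_m$ below $N_m$ lies in $O_m$. The lemma gives $g_m\in\Fin$, supported in $[N_m,\infty)$, with $\|g_m\|\ge1$, and a biholomorphism
$$\Phi_m\colon\theta(x_m)\to\theta(x_m+g_m),\qquad\|\Phi_m\|_{k_m,2.2}<2^{-m-8}.$$
Put $x_{m+1}=x_m+g_m$ and $\Psi_{m+1}=\Phi_m\Psi_m$.

The points $x_m$ converge to some $x\in C$, and $\|x-x_0\|=\infty$. We shall show that nevertheless $\theta(x)\cong Y$.

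For $i\le k_m$, \eqref{rules} gives $\kappa_i^{m+1}=\kappa_i^m\circ\varphi$ on $B_{2.1}$, where $\varphi$ is within $2^{-m-8}$ of the identity. So for all $l\ge m$ we have $\kappa_i^l=\kappa_i^m\circ\psi_l$ on $B_2$, where $\psi_l$ is injective, holomorphic and within $0.01$ of the identity. By Montel's theorem and a diagonal argument we may pass to a subsequence along which, for every $i$, the maps $\kappa_i^l$ converge locally uniformly on $B_2$ to a map $\kappa_i$.

For $i\le k_m$ we have $\kappa_i=\kappa_i^m\circ\psi$, with $\psi$ within $0.01$ of the identity. Thus $\psi(B_2)\supset B_1$. In particular $\psi$ is nondegenerate, so it is injective by Hurwitz's theorem. It follows that the $\kappa_i\colon B_2\to Y$ are embeddings whose images cover every $K_m$, and hence cover $Y$.

The code of $\theta(x_l)$ consists of the sets $\{(z,w):\kappa_i^l(z)=\kappa_j^l(w)\}$. As $\theta$ is continuous on $C$, these converge to the sets $R_{ij}$ of the code of $\theta(x)$. We claim that, for $z,w\in B_2$,
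$$(z,w)\in R_{ij}\iff\kappa_i(z)=\kappa_j(w).$$
The implication from left to right follows from locally uniform convergence. Conversely, suppose that $\kappa_i(z)=\kappa_j(w)$. Since $\kappa_j$ is an open embedding, for large $l$ there are points $w_l\to w$ with $\kappa_j^l(w_l)=\kappa_i^l(z)$. So $(z,w)\in R_{ij}$.

Let $\iota_i$ be the charts of $\theta(x)$. By the claim, the rule $\iota_i(z)\mapsto\kappa_i(z)$, $z\in B_2$, defines a bijective local biholomorphism $\theta(x)\to Y$. Thus $\theta(x)\cong\theta(x_0)$, although $x$ and $x_0$ are not $E_2$-equivalent.
\end{proof}

\end{document}
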